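# Sharp propagation of chaos for singular fractional particle systems beyond pathwise uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ particles driven by independent fractional Brownian motions of index $H\in(0,1)$, with a pair interaction in $L^q_tB^\alpha_{\infty,\infty}$, $\alpha<0$. Galeati, Lê and Mayorcas proved mean-field convergence at rate $N^{-1/2}$ for subcritical kernels with $\alpha>1-\frac1{2H}$. We lower this threshold to $\frac12-\frac1{2H}$ with no loss in the rate. In the whole range we also prove that the finite-dimensional distributions of $k$ particles converge at rate $k/N$ in total variation. In dimension $d\ge2$ the range is optimal up to its endpoint.

## 1. Introduction

Fix $T>0$ and $H\in(0,1)$. Let $W^1,\dots,W^N$ be independent $d$-dimensional fractional Brownian motions (fBm) of index $H$. The initial positions are i.i.d. with an arbitrary law and are independent of the noise. We compare

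$$X^i_t=X^i_0+\frac1{N-1}\sum_{j\ne i}\int_0^tb_r(X^i_r,X^j_r)\,dr+W^i_t,\qquad 1\le i\le N,\tag{1}$$

$$\bar X_t=\bar X_0+\int_0^tb_r(\bar X_r,\bar\mu_r)\,dr+W_t,\qquad\bar\mu_t=\mathcal L(\bar X_t).\tag{2}$$

Here $b(x,\mu)=\int b(x,y)\mu(dy)$. We write $\mathcal C^\alpha=B^\alpha_{\infty,\infty}$, $L^q\mathcal C^\alpha=L^q([0,T];\mathcal C^\alpha)$, $\frac1q+\frac1{q'}=1$ and $\mu^N_t=\frac1N\sum_i\delta_{X^i_t}$. The norm of $L^m(\Omega)$ is $\|\cdot\|_m$.

### Previous results

Galeati, Lê and Mayorcas [1, Theorem 1.1] treat $b\in L^q\mathcal C^\alpha$ with

$$\alpha>\max\Big\{1-\frac1{Hq'},\ 1-\frac1{2H}\Big\}.$$

They prove strong well-posedness, and the rate $N^{-1/2}$ both for the synchronous coupling and for Lipschitz observables of $\mu^N$. To my knowledge this is the best known range for general Besov kernels. Pathwise methods cannot go further. Hess-Childs and Rowan [2] show that below $1-\frac1{2H}$ pathwise uniqueness can fail if $H\ge\frac12$, and pathwise stability can fail if $H<\frac12$.

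Below that threshold, the following is known.

- For a single SDE, weak existence holds for subcritical drifts with $\alpha>\frac12-\frac1{2H}$ [3]. Weak uniqueness holds there for time-independent drifts when $H\le\frac12$ [4]. It also holds for bounded drifts when $H<\frac{1+\sqrt5}4$ [5].
- For convolution kernels, (2) has a solution when $q=\infty$ and $\alpha>1-\frac1H$ [6]. Propagation of chaos in that regime is listed as open in [1].

The sharp local rate $k/N$ is due to Lacker [7] for Brownian noise. Its extensions to fBm [8, 9] concern function-valued drifts and rely on Girsanov's theorem. For Brownian noise, other singular kernels are treated under structural or integrability assumptions, for example in [10, 11].

### Results

A function of $(t,x)$ is called *smooth* if it is measurable in $t$ and bounded together with all its $x$-derivatives. We write $b^n\to b$ if the $b^n$ are smooth, bounded in $L^q\mathcal C^\alpha$, and converge to $b$ in $L^1\mathcal C^{\alpha'}$ for all $\alpha'<\alpha$. Such sequences always exist.

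A *weak solution* of (1) or (2) is a pair $(X,W)$ of continuous processes with three properties.

- $X_0$ and $W$ have the prescribed laws.
- For each $t$, $X|_{[0,t]}$ and $W$ are conditionally independent given $W|_{[0,t]}$.
- The equation holds, with the drift integral defined as the limit in probability of the integrals of some sequence $b^n\to b$.

The solution is *regular* if $\theta=X-X_0-W$ satisfies

$$\|\theta_t-\theta_s\|_2\le\varpi(s,t)^{(1-H)/2}(t-s)^\gamma\tag{3}$$

for some $\gamma>H$ and some control $\varpi$, that is, a continuous superadditive function vanishing on the diagonal. Restrictions of this kind are standard for distributional drifts [1, 4].

For a finite set $S\subset[0,T]$, write $X_S=(X_s)_{s\in S}$ and $\bar\mu_S=\mathcal L(\bar X_S)$.

**Theorem A.** *Let $H\in(0,1)$, $q\in(1,\infty]$ and $b\in L^q\mathcal C^\alpha$, where*

$$\max\Big\{1-\frac1{Hq'},\ \frac12-\frac1{2H}\Big\}<\alpha<0.\tag{4}$$

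*(a) Equations (1) and (2) have regular weak solutions, and the laws of $X$ and $\bar X$ are unique in this class. They are the weak limits of the laws for any sequence $b^n\to b$.*

*(b) For every finite $S\subset[0,T]$ and $1\le k\le N$,*

$$\big\|\mathcal L(X^1_S,\dots,X^k_S)-\bar\mu_S^{\otimes k}\big\|_{TV}\le C\,\frac kN .$$

*(c) For every $m<\infty$, every $\varphi\in W^{1,\infty}$ and every bounded measurable $\phi$,*

$$\Big\|\sup_{t\le T}|\langle\varphi,\mu^N_t-\bar\mu_t\rangle|\Big\|_m\le\frac{C\|\varphi\|_{W^{1,\infty}}}{\sqrt N},\qquad\Big\|\frac1N\sum_i\phi(X^i_S)-\bar\mu_S(\phi)\Big\|_m\le\frac{C\|\phi\|_\infty}{\sqrt N}.$$

*The constants depend only on $H,\alpha,q,d,T,m,|S|$ and an upper bound for $\|b\|_{L^q\mathcal C^\alpha}$.*

**Theorem B.** *Let $d\ge2$, $T=1$ and $\alpha<0$, and suppose that $\alpha$ is strictly below the maximum in (4). There are an initial law and smooth kernels $b^N$ with $\|b^N\|_{L^q\mathcal C^\alpha}\to0$ such that $\bar X=\bar X_0+W$ for every $N$, while the $N$-particle system with kernel $b^N$ satisfies*

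$$\liminf_{N\to\infty}\ \sup_{t\le1}\|\mathcal L(X^1_t)-\bar\mu_t\|_{TV}>0.$$

*If $\alpha<\frac12-\frac1{2H}$, the $b^N$ can be taken to be time-independent convolution kernels for which $E\langle\varphi,\mu^N_1-\bar\mu_1\rangle\not\to0$ with $\varphi(x)=\sin x_2$.*

Condition (4) contains the whole range $\alpha<0$ of [1], and the first estimate in (c) is the mean-field estimate of [1]. Part (b) is new for distributional kernels even within the range of [1]. For time-independent kernels the comparison is as follows.

| Setting | [1] | Theorem A |
|---|---|---|
| $b\in\mathcal C^\alpha$, $\alpha<0$ | $H<\frac1{2-2\alpha}$ | $H<\frac1{1-2\alpha}$ |
| bounded measurable $b$ | $H<\frac12$ | $H<1$ |
| Brownian noise | $\alpha>0$ | $\alpha>-\frac12$ |
| $k$-particle marginals | Wasserstein, $k/\sqrt N$ | total variation, $k/N$ |

We do not treat the endpoint, or the case $H\ge1/q'$, where subcriticality forces $\alpha>0$. We claim no synchronous coupling estimate, since by [2] strong solutions need not exist under (4).

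**Method.** We run the particle system up to time $u$. After $u$, each particle interacts only with the conditional laws of the others, as in Lacker's independent projection [12]. Varying $u$ interpolates between (1) and (2), in the spirit of master equation arguments [13].

The two dynamics have the same drift at time $u$. The error therefore comes only from revealing the noise, and it is controlled by estimates for a single particle. We obtain these from a Duhamel series, using Gaussian integration by parts as in [14, 15].

## 2. Notation

Condition (4) says that $\max\{\frac1q,\frac{1-H}2\}<1-H+\alpha H$. Fix $a>|\alpha|H$ and $p$ such that

$$\max\Big\{\frac1q,\frac{1-H}2\Big\}<\frac1p<1-H-a .$$

Then $a<\frac{1-H}2<\frac1p$. Put $\epsilon=1-H-a-\frac1p$ and $\frac1{\tilde p}=\frac1p+a$. Fix also $\eta,\kappa$ with

$$0<2\eta<\kappa<H,\qquad\sigma:=\tfrac12-\eta<\tfrac1p .$$

Let $G_\tau$ denote convolution with $\mathcal N(0,\tau^{2H}I)$. We use the standard bounds $\|\nabla^lG_\tau g\|_\infty\le C\tau^{(\alpha-l)H}\|g\|_{\mathcal C^\alpha}$ for $l=0,1$ and $\tau\le T$.

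In Sections 2–5 the kernel $b$ is smooth. Constants $C$ depend on it only through $\|f\|_{L^q}$, where $f(r)=1+\|b_r\|_{\mathcal C^\alpha}$. We may assume $T\in S$. For $u<T$ put

$$\varrho(u)=\min\{s-u:s\in S,\ s>u\},\qquad\Lambda(u)=\|(\cdot-u)^{-\sigma}f\|_{L^p(u,T)},$$

$$\ell=\Lambda\varrho^{-\eta},\qquad\bar\ell=\ell+\varrho^{-1/2}.$$

Since $f^p\in L^{q/p}$ with $q/p>1$, and $\sigma p<1$, Young's inequality bounds $\Lambda$ in $L^r$ for some $r>1/\sigma$. As $\sigma+\eta=\frac12$, the function $\ell$ is bounded in $L^{r'}$ for some $r'>2$. Hence

$$\int_0^T\ell\,\bar\ell\,du\le C.\tag{5}$$

We use the Mandelbrot–Van Ness representation with a two-sided Brownian motion $B$. Set

$$R^u_s=c_H\int_u^{s\vee u}(s-r)^{H-1/2}dB_r .$$

Then $X_0+W=\xi+R^0$, where $\xi$ is an $\mathcal F_0$-measurable continuous path. Here $\mathcal F_t$ is generated by the solution and the Brownian motions up to time $t$, and $E_t=E[\,\cdot\,|\mathcal F_t]$.

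We write $\mathsf d(\mu,\nu)=\|\sqrt\mu-\sqrt\nu\|_{L^2}$ for the Hellinger distance. It is a Hilbert space distance, its square is jointly convex, and

$$|\mu(\phi)-\nu(\phi)|\le\mathsf d(\mu,\nu)\big(\mu(\phi^2)^{1/2}+\nu(\phi^2)^{1/2}\big).\tag{6}$$

## 3. Estimates for one particle

Fix $u<T$. A *$u$-input* is the law $\pi$ of $z+R^u$, where $z$ is a continuous path independent of $R^u$. All estimates are uniform in $u$ and $\pi$. They remain true, with the same proofs, if $R^u$ is replaced by $R^u/\sqrt2$.

For a smooth drift $v$, let $Y=\Gamma_u\omega$ solve $Y_s=\omega_s+\int_u^{s\vee u}v_r(Y_r)dr$. For $\omega\sim\pi$ define

$$\mathcal M(v,\pi)=\mathcal L(Y_S),\qquad\mathcal B(v,\pi)_r(x)=E\,b_r(x,Y_r).$$

Both are linear in $\pi$.

Let $[v]$ be the infimum of $\|f_1\|_{L^p}+\|f_0\|_{L^{\tilde p}}$ over all $f_0,f_1\ge0$ such that

$$\|G_\tau v_r\|_\infty\le f_1(r)\tau^{\alpha H}+f_0(r)\qquad(u<r<T,\ 0<\tau\le T).$$

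This is a norm. Put $[v]_\beta=[(\cdot-u)^\beta v]$.

### The Duhamel series

For a functional $\Psi$ of the path, put $L^v_t\Psi(\omega)=v_t(\omega_t)\cdot\nabla_x\Psi(\omega+x1_{(t,T]})|_{x=0}$. Let $F$ be a smooth function of $\omega_S$. Differentiating the ODE flow in its initial time gives

$$F\circ\Gamma_u=F+\int_u^TL^v_t(F\circ\Gamma_t)\,dt.\tag{7}$$

Iteration leads to the terms

$$\mathcal M_n(v^1,\dots,v^n;\pi)(F)=\int_{u<t_1<\dots<t_n<T}\pi\big(L^{v^1}_{t_1}\cdots L^{v^n}_{t_n}F\big)\,dt .$$

Define $\mathcal B_n(v^1,\dots,v^n;\pi)_r(x)$ by the same formula with $F=b_r(x,\omega_r)$. In that case only $t_n<r$ contributes.

**Lemma 1.** *Let $u=t_0<t_1<\dots<t_n<T$, with $t_1,\dots,t_n\notin S$. Let $\tau_k^-$ and $\tau_k^+$ be the distances from $t_k$ to its left and right neighbours in $S\cup\{t_0,\dots,t_n\}$, and let $\hat\tau_k=\tau_k^-\wedge\tau_k^+$. Then*

$$\big|\pi(L^{v^1}_{t_1}\cdots L^{v^n}_{t_n}F)\big|\le\big(Cn^{(1/2-H)_+}\big)^n\,\|F\|_\infty\prod_{k=1}^n(\tau_k^+)^{-H}\|G_{c\hat\tau_k}v^k_{t_k}\|_\infty .$$

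*If $F=\phi(\omega_r)$ with $r>t_n$, one may take $S=\{r\}$ and replace $\|F\|_\infty$ by $\|G_{c(r-t_n)}\phi\|_\infty$.*

*Proof.* Let $\mathcal H$ be the Cameron–Martin space of $R^u$. Suppose that $e$ vanishes up to time $u$ and that $e'\in C^1_c$. Then $e$ is the fractional integral of order $H+\frac12$ of the left-sided derivative of order $H-\frac12$ of $e'$. By Plancherel's theorem,

$$\|e\|_{\mathcal H}\le C\|e'\|_{\dot H^{H-1/2}(\mathbb R)}.\tag{8}$$

Let $\chi_k$ be a rescaled copy of a fixed smooth step, rising from $0$ to $1$ inside $(t_k,t_k+\tau_k^+)$. Let $\psi_k$ be a rescaled copy of a fixed bump, with $\psi_k(t_k)=1$ and support within distance $\hat\tau_k/2$ of $t_k$.

Rescaled copies $\varphi_k$ of a test function, with disjoint supports of lengths $l_k$, satisfy

$$\Big\|\sum x_k\varphi_k\Big\|^2_{\dot H^s}\le C\sum x_k^2\,l_k^{1-2s},\qquad 0\le s\le2.$$

This is clear for $s=0$ and $s=2$, and follows in between by interpolation. Apply it to the $\psi_k$ with $s=H+\frac12$. If $H\ge\frac12$, apply it also to the $\chi_k'$ with $s=H-\frac12$. If $H<\frac12$, use for the $\chi_k'$ the embedding $L^{1/(1-H)}\subset\dot H^{H-1/2}$ and Hölder's inequality. With $|x|$ the Euclidean norm, we obtain

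$$\Big\|\sum x_k\hat\tau_k^H\psi_k\Big\|_{\mathcal H}\le C|x|,\qquad\Big\|\sum x_k(\tau_k^+)^H\chi_k\Big\|_{\mathcal H}\le Cn^{(1/2-H)_+}|x|.$$

Put $\lambda_k=c\,n^{-(1/2-H)_+}(\tau_k^+)^H$, and let $\gamma_k,\gamma_k'$ be independent standard Gaussian vectors. For small $c$, the covariance of $R^u$ dominates that of

$$\sum_k\big(\lambda_k\chi_k\gamma_k+(c\hat\tau_k)^H\psi_k\gamma_k'\big).$$

So $\omega\sim\pi$ can be realised as this sum plus an independent path.

At every relevant time, $\chi_k$ agrees with $1_{(t_k,T]}$. In particular $\omega_{t_1},\dots,\omega_{t_k}$ do not depend on $\gamma_k$. Gaussian integration by parts therefore gives

$$\pi(L^{v^1}_{t_1}\cdots L^{v^n}_{t_n}F)=E\Big[F(\omega)\prod_k\lambda_k^{-1}\,\gamma_k\cdot v^k_{t_k}(\omega_{t_k})\Big].$$

The variable $\gamma_k'$ enters only through $\omega_{t_k}$. Integrating it out replaces $v^k_{t_k}$ by $G_{c\hat\tau_k}v^k_{t_k}$, which proves the bound. For the last assertion, add one more bump at $r$. ∎

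**Lemma 2.** *Let $f_0,f_1\ge0$ with $\|f_1\|_{L^p}+\|f_0\|_{L^{\tilde p}}\le1$. With $t_0=0$, $t_{n+1}=t$ and $\tau_k=t_{k+1}-t_k$, set*

$$J_n(t)=\int_{0<t_1<\dots<t_n<t}\Big(\frac t{t_1}\Big)^\kappa\prod_{k=1}^n\Big(f_1(t_k)\big(\tau_{k-1}^{\alpha H}+\tau_k^{\alpha H}\big)+f_0(t_k)\Big)\tau_k^{-H}\,dt_1\cdots dt_n .$$

*Let $J_n'$ be the same integral with an extra factor $\tau_n^{\alpha H}$. Then*

$$\sup_{t\le T}J_n(t)+\|J_n'\|_{L^{1/a}(0,T)}\le\big(Cn^{-(1-H-a)}\big)^n.$$

*The factor $\tau_0^{\alpha H}$ may be replaced by any function of $t_1$ that is bounded in $L^{1/a}$.*

*Proof.* Write $\|\cdot\|_{(x)}$ for the norm of $L^{1/x}$, and let $l=T/n$. We first prove the following claim. Let $x,y\in\{0,a\}$, and let $I$ be an interval of length at most $l$. Then

$$\Big\|t\mapsto\int_{I\cap(0,t)}(t-s)^{-H-x-y}\Big(\frac ts\Big)^\kappa g(s)\,ds\Big\|_{(x)}\le Cl^\epsilon\|g\|_{(1/p+a-y)}.\tag{9}$$

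Since $(t/s)^\kappa\le1+((t-s)/s)^\kappa$, it suffices to treat the kernels $(t-s)^{-\vartheta}s^{-\beta}$ with $\beta\in\{0,\kappa\}$ and $\vartheta=H-\beta+x+y$. Note that $x<\vartheta<1-\epsilon$.

By Hölder's inequality, $\tilde g=s^{-\beta}g1_I$ satisfies

$$\|\tilde g\|_{(1-\vartheta+x-\epsilon/2)}\le Cl^{\epsilon/2}\|g\|_{(1/p+a-y)}.$$

On $\{t-s\le l\}$, use Young's inequality and $\|\tau^{-\vartheta}1_{\tau\le l}\|_{(\vartheta+\epsilon/2)}=Cl^{\epsilon/2}$. On $\{t-s>l\}$, use $\|\tau^{-\vartheta}1_{\tau>l}\|_{(x)}=Cl^{x-\vartheta}$ and $\|\tilde g\|_{L^1}\le l^{\vartheta-x+\epsilon/2}\|\tilde g\|_{(1-\vartheta+x-\epsilon/2)}$. This proves (9).

Cut $[0,T]$ into at most $3n$ intervals of length at most $l$, on each of which the norms of $f_1$ and $f_0$ are at most $n^{-1/p}$. There are at most $16^n$ ways to assign the ordered times $t_k$ to these intervals.

For every gap except $\tau_0$, use $\tau^{\alpha H}\le C\tau^{-a}$. Expand the product into $3^n$ terms. In each term the $k$-th factor puts an exponent $x_k$ on its left gap and $y_k$ on its right gap. The pair $(x_k,y_k)$ is $(a,0)$ or $(0,a)$ if the factor contains $f_1$, and $(0,0)$ if it contains $f_0$. Put $x_{n+1}=0$ for $J_n$, and $x_{n+1}=a$ for $J_n'$.

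Now integrate $t_1,t_2,\dots$ in turn. The starting function, $1$ or $\tau_0^{\alpha H}$, lies in $L^{1/x_1}$. Multiplication by $f_1$ or $f_0$ on the assigned interval maps $L^{1/x_k}$ to $L^{1/(1/p+a-y_k)}$ with norm at most $n^{-1/p}$. By (9), the integration in $t_k$ maps this space to $L^{1/x_{k+1}}$ with norm at most $Cn^{-\epsilon}$. Finally, $\frac1p+\epsilon=1-H-a$. ∎

**Proposition 3.** *Let $\beta_k\ge0$ with $\beta=\sum\beta_k\le\kappa$, and suppose that the pairs $(v^k,\beta_k)$ take at most four distinct values. There is a sequence $c_n=C^{n+1}n^{-cn}$, with $c>0$, such that for every scalar function $\vartheta$ of time,*

$$\|\mathcal M_n\|_{TV}\le c_n\,\varrho^{-\beta}\prod_k[v^k]_{\beta_k},\qquad[\vartheta\mathcal B_n]_\beta\le c_n\|\vartheta f\|_{L^p}\prod_k[v^k]_{\beta_k}.$$

*Moreover $\mathcal M(v,\pi)=\sum_n\mathcal M_n(v,\dots,v;\pi)$, and likewise for $\mathcal B$.*

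*Proof.* After normalisation, the drifts $(\cdot-u)^{\beta_k}v^k$ have a common pair $(f_1,f_0)$ of bounded norm. The weights contribute at most $(t_1-u)^{-\beta}$.

For $\mathcal B_n$ at time $r$, this is at most $(r-u)^{-\beta}\big(\frac{r-u}{t_1-u}\big)^\kappa$. Apply Lemma 1 to $\phi=G^x_\tau b_r(x,\cdot)$, using

$$\|G^x_\tau G^y_{\tau'}b_r\|_\infty\le Cf(r)\big(\tau^{\alpha H}+\tau'^{\,\alpha H}\big).$$

Up to the prefactor of Lemma 1, the pair $(fJ_n,fJ_n')$ is then admissible for $(\cdot-u)^\beta\mathcal B_n$. For $n=0$, take $J_0=1$ and $J_0'=(\cdot-u)^{\alpha H}$. Lemma 2 and Hölder's inequality give the bound, because

$$1-H-a-(\tfrac12-H)_+>0 .$$

For $\mathcal M_n$, fix the numbers $n_l$ of times $t_k$ in the intervals into which $S$ cuts $(u,T]$. There are at most $|S|^n$ choices. For each, the bound of Lemma 1 factorises over the intervals. If the first interval contains $t_1$, use its weight $(\varrho/(t_1-u))^\kappa$. Otherwise $(t_1-u)^{-\beta}\le\varrho^{-\beta}$. Conclude by Lemma 2 and $\prod n_l^{-n_l}\le(|S|/n)^n$.

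It remains to consider the remainder in the iteration of (7). It has the same form, with $F$ replaced by $L^v_{t_{n+1}}(F\circ\Gamma_{t_{n+1}})$. This functional is bounded by a constant depending only on $v$ and $F$, and it depends only on $\omega|_{S\cup[t_{n+1},T]}$. Add $t_{n+1}$ to $S$. On $[t_{n+1},T]$ all the steps then equal $1$ and all the bumps vanish, so the proof of Lemma 1 applies. The remainder therefore tends to zero. ∎

In particular, $\mathcal M$ and $\mathcal B$ are given by everywhere convergent power series in $v$. Write $D$ for the derivative in $v$. On a ball $[v]\le L$, and for $0\le\beta\le2\eta$,

$$\begin{aligned}[\vartheta\,D\mathcal B\,w]_\beta&\le C\|\vartheta f\|_{L^p}[w]_\beta,&[D^2\mathcal B(w,w)]_\beta&\le C[w]^2_{\beta/2},\\ \|D\mathcal M\,w\|_{TV}&\le C\varrho^{-\beta}[w]_\beta,&\|D^2\mathcal M(w,w)\|_{TV}&\le C\varrho^{-\beta}[w]^2_{\beta/2}.\end{aligned}\tag{10}$$

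### Hellinger bounds and shifts

Positivity upgrades these bounds from total variation to Hellinger distance. The argument is the one behind Glaeser's inequality [16].

**Lemma 4.** *Let $[v],[v+w]\le L$ and $\mathsf d=\mathsf d(\mathcal M(v+w,\pi),\mathcal M(v,\pi))$. If $w$ vanishes after time $u+\rho$, then $\mathsf d\le C[w]\min(1,\rho/\varrho)^{\kappa/2}$. In general, $\mathsf d\le C\varrho^{-\eta}[w]_\eta$.*

*Proof.* Let $\hat w=2Lw/[w]$. With respect to a common dominating measure, $\mathcal M(v+\lambda\hat w,\pi)$ has density $P_\lambda=\sum_m\lambda^mp_m$. Put $Q=\sum_{m\ge1}|p_m|$. Each term of $Q$ contains a factor $\hat w$, and $[\hat w]_\kappa\le2L\rho^\kappa$. Proposition 3 therefore gives

$$\int Q\le C\min(1,\rho/\varrho)^\kappa.$$

For $|\lambda|\le1$ we have $P_{\pm\lambda}\ge0$, so $|\lambda p_1|\le p_0+\lambda^2Q$. Together with $|p_1|\le Q$, this implies $|p_1|\le2\sqrt{p_0Q}$. Hence

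$$|P_\lambda-p_0|\le2|\lambda|\sqrt{p_0Q}+\lambda^2Q .$$

With $x=|\sqrt{P_\lambda}-\sqrt{p_0}|$, the left side is at least $x\max(x,\sqrt{p_0})$. It follows that $x\le3|\lambda|\sqrt Q$. Taking $\lambda=[w]/2L$ proves the first bound.

For the second, add the restrictions of $w$ to $(u+\varrho,T]$ and to the intervals $(u+\rho/2,u+\rho]$, $\rho=2^{-j}\varrho$, one at a time. The resulting sum converges because $\kappa/2>\eta$. ∎

Now let $0<2h<\varrho$, with $S\cap[u-h,u]=\emptyset$. For $M\ge1$, call a continuous path $\zeta$ on $[0,\infty)$ an *$M$-shift* if it vanishes up to time $u-h$ and

$$|\zeta^{(l)}(s)|\le M\sqrt h\,(s-u)^{H-1/2-l}\qquad(s\ge u+h,\ l=0,1,2).$$

**Lemma 5.** *Let $\tilde\pi$ be the translate of $\pi$ by an $M$-shift $\zeta$. Put $\Delta=\tilde\pi-\pi$ and $\delta=M\sqrt h$. Suppose that $[v]\le L$ and $[v]_{-\sigma}\le L\Lambda$, and write $\langle w\rangle=[w]_{\eta-\sigma}+\Lambda[w]_\eta$. Then*

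1. $[\mathcal B(v,\Delta)]_\eta\le C\delta\Lambda$;
2. $[D\mathcal B(v,\Delta)w]_{2\eta}\le C\delta\langle w\rangle$;
3. $\|D\mathcal M(v,\Delta)w\|_{TV}\le C\delta\big(\varrho^{-2\eta}\langle w\rangle+\varrho^{-1/2-\eta}[w]_\eta\big)$;
4. $\mathsf d(\mathcal M(v,\tilde\pi),\mathcal M(v,\pi))\le C\delta\bar\ell$.

*Proof.* Let $\rho_j=2^jh$. A dyadic partition of unity gives $\zeta=\sum_{j\ge0}\zeta_j$, where $\zeta_j$ vanishes after $u+2\rho_j$. For $j\ge1$ it also vanishes before $u+\rho_j/2$, and (8) gives $\|\zeta_j\|_{\mathcal H}\le C\delta\rho_j^{-1/2}$. Write $R^u=R'+R''$ in law, with $R',R''$ independent copies of $R^u/\sqrt2$.

*Items 1–3.* Let $u+\tau$ be the first time after $u$ at which the functional in Lemma 1 evaluates the path. We claim that replacing $\pi$ by $\Delta$ multiplies the bound of that lemma by $C\delta\tau^{-1/2}$.

This is trivial if $\tau<2h$. Otherwise $\zeta$ may be replaced by $\sum_{2\rho_j>\tau}\zeta_j$, whose $\mathcal H$-norm is at most $C\delta\tau^{-1/2}$. Apply Lemma 1 to $R'$, conditionally on $R''$. By the Cameron–Martin theorem, the translation changes the law of $R''$ by at most $C\delta\tau^{-1/2}$ in total variation. This proves the claim.

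For $\mathcal B_0$ at time $r$ we have $\tau=r-u$. Since $\eta-\frac12=-\sigma$, we get $[\mathcal B_0]_\eta\le C\delta\Lambda$.

For $\mathcal B_n$ with $n\ge1$ we have $\tau=t_1-u$, and we absorb $\tau^{-1/2}$ into the first drift.

- If the first drift is $v$, take $\beta_1=\eta$, which produces $[v]_{-\sigma}$. A later factor $w$ receives the weight $\eta$.
- If the first drift is $w$, take $\beta_1=2\eta$, which produces $[w]_{\eta-\sigma}$.

This proves items 1 and 2. For $\mathcal M_n$ we have $\tau^{-1/2}\le(t_1-u)^{-1/2}+\varrho^{-1/2}$, which gives item 3.

*Item 4.* Translate by one $\zeta_j$ at a time. The indices with $2\rho_j\ge\varrho$ contribute at most $C\sum\|\zeta_j\|_{\mathcal H}\le C\delta\varrho^{-1/2}$.

Let $2\rho_j<\varrho$. If the drift is switched off on $[u,u+2\rho_j]$, then adding a multiple of $\zeta_j$ to the input does not change $Y_S$. By Lemma 4, the laws of $Y_S$ for all such translates therefore lie within Hellinger distance

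$$D_j=C\Lambda\rho_j^\sigma(\rho_j/\varrho)^{\kappa/2}$$

of one another.

For $j\ge1$ and $\lambda:=\sqrt2\|\zeta_j\|_{\mathcal H}\le1$ we can do better. Write $R''=\gamma\zeta_j/\lambda+R^\perp$, with $\gamma$ standard Gaussian and independent of $R^\perp$. Condition on $z$ and $R^\perp$, and let $\mu_x$ be the law of $Y_S$ given $\gamma=x$. By the preceding argument applied to $R'$, the family $(\mu_x)$ has diameter at most $D_j$.

Let $\mu=E\mu_\gamma$, and let $\gamma'$ be an independent copy of $\gamma$. By (6),

$$|E\mu_{\gamma+\lambda}(\phi)-\mu(\phi)|=\big|E\big[(e^{\lambda\gamma-\lambda^2/2}-1)(\mu_\gamma(\phi)-\mu_{\gamma'}(\phi))\big]\big|\le C\lambda D_j\,\mu(\phi^2)^{1/2}.$$

Thus the $\chi^2$-divergence, and hence $\mathsf d^2$, is at most $C\lambda^2D_j^2$. Convexity removes the conditioning.

In all cases index $j$ contributes at most $C\delta\rho_j^{-1/2}D_j$. These terms sum to at most $C\delta\Lambda\varrho^{-\eta}$. ∎

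## 4. The decoupled system

Given $u$-inputs $\pi^1,\dots,\pi^N$, consider

$$v^j=\frac1{N-1}\sum_{l\ne j}\mathcal B(v^l,\pi^l),\qquad\mu^j=\mathcal M(v^j,\pi^j).\tag{11}$$

This is a McKean–Vlasov system with Lipschitz coefficients, so it has a unique solution. We call the $\mu^j$ its *outputs*.

The system can be restarted at any $u'>u$. Indeed, the law of a path whose drift is stopped at $u'$ is a $u'$-input.

**Lemma 6.** *We have $[v^j]\le L$ and $[v^j]_{-\sigma}\le L\Lambda$, with $L$ independent of $N$, $u$ and the inputs.*

*Proof.* Restart at $u'$ and put $x(t)=\max_j[v^j1_{[u',t]}]$. This function is continuous and vanishes at $u'$. Proposition 3 gives

$$x(t)\le\|f\|_{L^p(u',t)}\sum_nc_nx(t)^n.$$

So $x(t)\le1$ as long as $\|f\|_{L^p(u',t)}\sum c_n<1$. Boundedly many such intervals cover $[u,T]$, which proves the first bound. The second follows from Proposition 3 with $\vartheta=(\cdot-u)^{-\sigma}$. ∎

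We shall use the following form of Gronwall's lemma. Suppose that bounded drifts $w^j$ satisfy

$$w^j=\frac1{N-1}\sum_{l\ne j}\mathcal K^lw^l+e^j,$$

where each $\mathcal K^l$ is an average of operators $D\mathcal B(v,\pi)$ with $[v]\le L$. Then

$$\max_j[w^j]_\beta\le C\max_j[e^j]_\beta\qquad(0\le\beta\le2\eta).\tag{12}$$

To see this, cut $[u,T]$ into boundedly many intervals on which $C\|f\|_{L^p}\le\frac12$. Apply (10) with $\vartheta$ the indicator of each interval in turn, using that $(\mathcal K^lw)_r$ depends only on $w|_{[u,r]}$.

A *move at particle $i$* replaces $\pi^i$ by a random $u$-input $\tilde\pi^i$ with mean $\pi^i$, and leaves the other inputs unchanged.

It is a *noise move* if $\tilde\pi^i$ is the conditional law of $z+\zeta+R^u$ given $\zeta$. Here $z$ is deterministic, $\zeta=R^{u-h}-R^u$, and $h$ is as in Lemma 5. Integration by parts in the Wiener integral shows that $\zeta$ is an $M$-shift with

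$$M=1+Ch^{-1/2}\sup_{u-h\le r\le u}|B_r-B_{u-h}|.$$

The moments of $M$ are finite and do not depend on $h$.

**Proposition 7.** *Let $\tilde\mu^j$ be the outputs after a move at particle $i$. Up to a constant factor, the following upper bounds hold.*

| | $\mathsf d(\tilde\mu^j,\mu^j)$ | $\lVert E\tilde\mu^j-\mu^j\rVert_{TV}$ |
|---|---|---|
| any move, $j\ne i$ | $1/N$ | $1/N^2$ |
| any move, $j=i$ | $1$ | $1/N$ |
| noise move, $j\ne i$ | $M\sqrt h\,\ell/N$ | $h\,\ell^2/N^2$ |
| noise move, $j=i$ | $M\sqrt h\,\bar\ell$ | $h\,\ell\bar\ell/N$ |

*Proof.* Put $\Delta=\tilde\pi^i-\pi^i$ and $w^j=\tilde v^j-v^j$. Consider first a noise move, and let $\delta=M\sqrt h$. The measure $\Delta$ is an average, over an independent copy $\zeta'$, of differences of inputs related by the shift $\zeta-\zeta'$. So Lemma 5 applies to it.

*First order.* Subtracting the equations (11) gives

$$w^j=\frac1{N-1}\sum_{l\ne j}\mathcal K^lw^l+\frac{1_{j\ne i}}{N-1}\mathcal B(v^i,\Delta),\qquad\mathcal K^l=\int_0^1D\mathcal B(v^l+\lambda w^l,\tilde\pi^l)\,d\lambda .$$

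By (12) and Lemma 5(1), $[w^j]_\eta\le C\delta\Lambda/N$ for all $j$. Lemmas 4 and 5(4) now give the Hellinger bounds.

The equation for $w^i$ has no source term, because a particle does not interact with itself. So (10) with $\vartheta=(\cdot-u)^{-\sigma}$ gives

$$\langle w^i\rangle\le C\delta\Lambda^2/N.\tag{13}$$

*Second order.* Write

$$\mathcal B(\tilde v^l,\tilde\pi^l)-\mathcal B(v^l,\pi^l)=1_{l=i}\,\mathcal B(v^i,\Delta)+D\mathcal B(v^l,\pi^l)w^l+Q^l,$$

$$Q^l=\int_0^1\Big((1-\lambda)D^2\mathcal B(v^l+\lambda w^l,\pi^l)(w^l,w^l)+1_{l=i}\,D\mathcal B(v^i+\lambda w^i,\Delta)w^i\Big)d\lambda .$$

By (10), (13) and Lemma 5(2),

$$[Q^l]_{2\eta}\le C\delta^2\Lambda^2\big(N^{-2}+1_{l=i}N^{-1}\big).$$

Average over $l\ne j$ and take expectations. The term $\mathcal B(v^i,\Delta)$ has mean zero, and $D\mathcal B(v^l,\pi^l)$ is deterministic. Hence (12) gives

$$[Ew^j]_{2\eta}\le Ch\Lambda^2/N^2.$$

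Expand $\tilde\mu^j-\mu^j$ in the same way and take expectations. By (10), the terms not involving $\Delta$ contribute at most $Ch\ell^2/N^2$. The mixed term occurs only for $j=i$. By Lemma 5(3) and (13), it contributes at most $Ch\ell\bar\ell/N$.

For a general move, repeat the argument with unweighted norms. Bound the terms containing $\Delta$ by applying Proposition 3 to $\tilde\pi^i$ and $\pi^i$ separately. This gives in turn $[w^j]\le C/N$, $[Q^l]\le C(N^{-2}+1_{l=i}N^{-1})$ and $[Ew^j]\le C/N^2$. The first two rows follow from Lemma 4 and (10). ∎

## 5. The rates for smooth kernels

### Revealing the randomness

Let $\theta^j=X^j-X^j_0-W^j$. The path

$$Z^j_u=\xi^j+\theta^j_{\cdot\wedge u}+R^{0,j}-R^{u,j}$$

is $\mathcal F_u$-measurable. Let $\mu_u=(\mu^j_u)_j$ be the outputs of (11) when the $j$-th input is the conditional law of $Z^j_u+R^{u,j}$ given $\mathcal F_u$. At the final time, $\mu^j_T=\delta_{X^j_S}$. We connect $\bar\mu_S$ to $\mu_T$ by moves.

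*Initial moves.* Take $u=0$ and all inputs equal to $\mathcal L(\xi+R^0)$. All outputs then equal $\bar\mu_S$. Revealing $\xi^1,\dots,\xi^N$ in turn gives $N$ moves that end at $\mu_0$.

*Noise moves.* Fix $0<2h<\iota$. Call $u\in h\mathbb N\cap(0,T)$ *good* if $\operatorname{dist}(u,S)>\iota$. For good $u$, let $\hat Z^j$ be $Z^j_{u-h}$ plus the drift of (1) accumulated on $[u-h,u]$ with all positions frozen at time $u-h$. This path is $\mathcal F_{u-h}$-measurable.

Start (11) at time $u$, with the conditional laws of $\hat Z^j+R^{u-h,j}$ as inputs. Reveal the increments of $B^1,\dots,B^N$ on $[u-h,u]$ in turn. Conditionally on the past, each step is a noise move. Denote the successive outputs by $\mu_{u,0},\dots,\mu_{u,N}$.

Let $\mathcal W$ be the maximum over $j$ of the $1$-Wasserstein distances. In every $L^m(\Omega)$, with constants that may depend on $N$ and on the smooth kernel,

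$$\mathcal W(\mu_{u-h},\mu_{u,0})+\mathcal W(\mu_{u,N},\mu_u)=O(h^{1+H}),\qquad\mathcal W(\mu_u,\mu_{u'})=O\big(|u-u'|^{H\wedge\frac12}\big).\tag{14}$$

Indeed, after restarting, each pair consists of outputs of (11) with the same starting time. For coupled inputs $\omega^j,\tilde\omega^j$, the classical Gronwall argument bounds $\mathcal W$ by a constant times

$$\max_j\Big(\sum_{s\in S}E|\omega^j_s-\tilde\omega^j_s|+\int_0^TE|\omega^j_s-\tilde\omega^j_s|\,ds\Big).$$

In the first two pairs, the inputs differ only by the error from freezing a Lipschitz drift for time $h$, which is $O(h^{1+H})$. In the last pair, they differ by the drift and the noise generated between $u$ and $u'$.

List the initial moves, followed by the noise moves at the good times in chronological order. Write $o(1)$ for errors that vanish in every $L^m$ as $h\to0$ and then $\iota\to0$. The times that are not good form at most $|S|$ runs, each of length $O(\iota)$. By (14), the gaps between consecutive moves, together with the final gap to $\mu_T$, have total $\mathcal W$-length $o(1)$.

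For smooth $b$ the function $\Lambda$ is continuous, so (5) gives

$$\limsup_{h\to0}\sum_{u\text{ good}}h\,\ell(u)\bar\ell(u)\le C.\tag{15}$$

### Proof of (b) for smooth kernels

In tensor products below, factors that are not written are the base measures $\mu^j$, $j\le k$.

Let $\Sigma=\sum_{j\le k}\mathsf d_j^2$ be bounded, where $\mathsf d_j=\mathsf d(\tilde\mu^j,\mu^j)$. Then

$$\Big\|\bigotimes\tilde\mu^j-\bigotimes\mu^j\Big\|_{TV}\le2\sqrt\Sigma,\qquad\Big\|\bigotimes\tilde\mu^j-\bigotimes\mu^j-\sum_j(\tilde\mu^j-\mu^j)\Big\|_{TV}\le C\Sigma.\tag{16}$$

The first bound follows from the subadditivity of $\mathsf d^2$ on products.

For the second, write $\sqrt{\tilde\mu^j}=(1-\mathsf d_j^2/2)\sqrt{\mu^j}+e_j$, where $e_j\perp\sqrt{\mu^j}$ and $\|e_j\|\le\mathsf d_j$. Expand the tensor product into orthogonal terms. Up to $O(\Sigma)$ in $L^2$, it equals $\bigotimes\sqrt{\mu^j}+\sum_je_j\otimes\bigotimes_{l\ne j}\sqrt{\mu^l}$. Now square, and use that $\tilde\mu^j-\mu^j=2e_j\sqrt{\mu^j}+O(\mathsf d_j^2)$ in $L^1$.

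*The first $k$ initial moves.* Let $\lambda^j$ be the outputs after these moves, and let $\nu^j=E[\lambda^j|\xi^j]$ for $j\le k$. By Proposition 7, changing $\xi^i$ with $i\ne j$ changes $\lambda^j$ by at most $C/N$ in Hellinger distance. Convexity and the Efron–Stein inequality for the Hilbert space valued variable $\sqrt{\lambda^j}$ give

$$E\,\mathsf d(\lambda^j,\nu^j)^2\le Ck/N^2.$$

By (16), $E\|\bigotimes\lambda^j-\bigotimes\nu^j\|_{TV}\le Ck/N$. The $\nu^j$ are independent, and $\|E\nu^j-\bar\mu_S\|_{TV}\le C/N$ by Proposition 7. Hence

$$\Big\|E\bigotimes_{j\le k}\lambda^j-\bar\mu_S^{\otimes k}\Big\|_{TV}\le Ck/N.$$

*The other initial moves.* By (16) and Proposition 7, each changes $E\bigotimes_{j\le k}\mu^j$ by at most $Ck/N^2$. Their total is at most $Ck/N$.

*One good time.* Condition on $\mathcal F_{u-h}$. Put $\mu^j=\mu^j_{u,0}$ and $\delta^j_i=\mu^j_{u,i}-\mu^j_{u,i-1}$. In this step, $O(\cdot)$ refers to expected total variation and may depend on $N$, $b$ and $\iota$.

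Each $\delta^j_i$ is $O(\sqrt h)$ in all moments. Its conditional mean just before move $i$ is $O(h)$. Expanding the product therefore gives

$$E\bigotimes_{j\le k}\mu^j_{u,N}-\bigotimes_{j\le k}\mu^j=\sum_{j\le k}\sum_iE\delta^j_i+\sum_{j<l\le k}\sum_iE[\delta^j_i\otimes\delta^l_i]+O(h^{3/2}).$$

By Proposition 7, the first sum has norm at most $Ckh\ell\bar\ell/N$.

For the second sum we use orthogonality. All the $\mu^j_{u,i}$ are within Hellinger distance $O(\sqrt h)$ of $\mu^j$. Hence

$$\delta^j_i=2\sqrt{\mu^j}\Big(\sqrt{\mu^j_{u,i}}-\sqrt{\mu^j_{u,i-1}}\Big)+O(h).$$

Since $\delta^j_i$ has total mass zero, we can write $\delta^j_i=g^j_i\mu^j+O(h)$, where

$$\mu^j(g^j_i)=0,\qquad\|g^j_i\|_{L^2(\mu^j)}\le2\,\mathsf d(\mu^j_{u,i},\mu^j_{u,i-1}).$$

The functions $\Xi_{jl}=\sum_iE[g^j_i\otimes g^l_i]$ are centred in each of their two variables. They are therefore mutually orthogonal in $L^2(\bigotimes\mu^j)$. Separating the indices $i\in\{j,l\}$ from the others,

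$$\|\Xi_{jl}\|_{L^2}\le Ch\Big(\frac{\ell\bar\ell}N+N\frac{\ell^2}{N^2}\Big)\le\frac{Ch\ell\bar\ell}N.$$

There are at most $k^2$ pairs, so $\|\sum\Xi_{jl}\|_{L^1}\le\|\sum\Xi_{jl}\|_{L^2}\le Ckh\ell\bar\ell/N$.

*Conclusion.* Test against a Lipschitz function $F$ with $|F|\le1$, and sum over the good times. The errors $O(h^{3/2})$ and the gaps contribute $o(1)$. By (15),

$$|EF(X^1_S,\dots,X^k_S)-\bar\mu_S^{\otimes k}(F)|\le Ck/N.$$

The constant does not involve the Lipschitz norm of $F$, so (b) follows. ∎

### A moment bound

We show that for $m\ge2$ and bounded measurable $\phi$,

$$\Big\|\frac1N\sum_j\phi(X^j_S)-\bar\mu_S(\phi)\Big\|_m\le\frac{CA}{\sqrt N},\qquad A=\Big(\bar\mu_S(|\phi|^{2m})+\frac{\|\phi\|_\infty^{2m}}N\Big)^{\frac1{2m}}.\tag{17}$$

By approximation we may take $\phi$ Lipschitz. Number the moves by $n$, and let $i(n)$ be the particle moved. Let $d^j_n$ be the change of $\mu^j(\phi)$ at move $n$, minus its conditional mean. By Proposition 7 and (15), the absolute values of these conditional means sum to at most $C\|\phi\|_\infty/N$. Thus

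$$\Big|\phi(X^j_S)-\bar\mu_S(\phi)-\sum_nd^j_n\Big|\le C\|\phi\|_\infty/N+o(1).\tag{18}$$

The same argument, applied to $|\phi|^{2m}$ and stopped at any stage, shows that every output along the way, including $\mu^j_T$, satisfies $E\mu^j(|\phi|^{2m})\le CA^{2m}+o(1)$. We suppress the $o(1)$ terms from now on.

Put $\kappa_n=1$ for initial moves and $\kappa_n=\sqrt h\,\ell(u)$ for noise moves, so that $\sum\kappa_n^2\le CN$. By (6), Proposition 7 and Hölder's inequality,

$$\|d^j_n\|_m\le CA\kappa_n/N\qquad(j\ne i(n)).$$

For the remaining increments, (18) and Burkholder's inequality give $\|\sum_n|d^j_n|^2\|_{m/2}\le CA^2$ for each $j$.

The quadratic variation of the martingale $\frac1N\sum_n\sum_jd^j_n$ is at most

$$\frac2{N^2}\sum_j\sum_n|d^j_n|^2+\frac2{N^2}\sum_n\Big|\sum_{j\ne i(n)}d^j_n\Big|^2 .$$

Its $L^{m/2}$ norm is at most $CA^2/N$. Burkholder's inequality and (18) now prove (17).

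## 6. Proof of Theorem A

Condition (4) is open in $\alpha$, and $p<q$. After decreasing $\alpha$ slightly, we may therefore assume that every sequence $b^n\to b$ converges in $L^p\mathcal C^\alpha$. Write $\|g\|_{s,t}$ for the norm of $L^p([s,t];\mathcal C^\alpha)$.

### An a priori bound

**Lemma 8.** *For smooth $b$ and $g$, $i\ne j$ and $2\le m<\infty$,*

$$\Big\|\int_s^tg_r(X^i_r,X^j_r)\,dr\Big\|_m\le C\|g\|_{s,t}(t-s)^{H+\epsilon},\tag{19}$$

*uniformly in $N$. The same holds for two independent copies of $\bar X$. With $m=2$, it also holds whenever the drift terms are adapted and satisfy (3), with $C$ depending on $\varpi(0,T)$ and $\gamma$.*

*Proof.* We follow [1, 3] and use the stochastic sewing lemma [17, Theorem 3.1] in the following form. Let $m\le m'\le\infty$ and $\|Y\|_{s}=\|(E_s|Y|^m)^{1/m}\|_{m'}$. Let $A_{s,t}$ be $\mathcal F_t$-measurable and continuous in $L^m$, with

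$$\|A_{s,t}\|_s\le\varpi_1(s,t)^{\gamma_1},\qquad\|E_s(A_{s,t}-A_{s,r}-A_{r,t})\|_{m'}\le\varpi_2(s,t)^{\gamma_2},$$

where $\varpi_1,\varpi_2$ are controls, $\gamma_1>\frac12$ and $\gamma_2>1$. Then the dyadic Riemann sums of $A$ on $[s,t]$ converge, and their limit has $\|\cdot\|_s$-norm at most $C(\varpi_1^{\gamma_1}+\varpi_2^{\gamma_2})(s,t)$.

Write $X=(X^i,X^j)$ and $\theta=(\theta^i,\theta^j)$. Take $A_{s,t}=E_s\int_s^tg_r(X_r-\theta_r+\theta_s)dr$, whose Riemann sums converge to the integral in (19). The heat kernel bounds give

$$|A_{s,t}|\le C\|g\|_{s,t}(t-s)^{H+\epsilon},\qquad|E_s(A_{s,t}-A_{s,r}-A_{r,t})|\le C\|g\|_{s,t}(t-s)^\epsilon E_s|\theta_r-\theta_s|.$$

The first bound is a control raised to the power $1-a>\frac12$. Under (3), the $L^2$ norm of the second is at most a control raised to a power exceeding $\frac1p+\frac{1+H}2>1$. Taking $m=m'=2$ proves the last assertion.

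For smooth $b$, take $m'=\infty$. Let $Q$ be the least constant such that

$$\|\theta^j_t-\theta^j_s\|_s\le Q\|f\|_{L^p(s,t)}(t-s)^{H+\epsilon}$$

for all $j$ and all $t-s\le l$. It is finite, because $b$ is bounded and $f\ge1$. Since $2-2a-H>1$, sewing gives (19), in the conditional norm and for $t-s\le l$, with constant $C(1+Ql^\epsilon)$. Taking $g=b$ and $l$ small gives $Q\le C$. Summing over subintervals gives (19).

For two copies of $\bar X$, let $N\to\infty$ and use (b). ∎

### The supremum in (c)

Let $b$ be smooth, $\|\varphi\|_{W^{1,\infty}}\le1$ and $m\ge4/H$. For $\delta=t-s\le1$, put $\phi(\omega)=\varphi(\omega_t)-\varphi(\omega_s)$. By (19), all moment norms of $\phi(X^j)$ and $\phi(\bar X)$ are $O(\delta^H)$.

If $\delta\ge N^{-1/4}$, then $A\le C\delta^{2/m}$ in (17). If $\delta<N^{-1/4}$, truncate $\phi$ at level $\delta^{H/2}$ and apply (17) to the truncation. The remainder has $L^m$ norm at most $C\delta^3\le C\delta N^{-1/2}$ under both laws. In either case,

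$$\big\|\langle\varphi,\mu^N_t-\bar\mu_t\rangle-\langle\varphi,\mu^N_s-\bar\mu_s\rangle\big\|_m\le CN^{-1/2}(t-s)^{2/m}.$$

Kolmogorov's criterion, together with (17) at $t=0$, proves the first estimate in (c). The second is contained in (17).

### Existence

Let $b^n\to b$, with solutions $X^n$. By (19), the laws of $(X^n,W)$ are tight. Any limit point $(X,W)$ satisfies (3) and (19). The conditional independence passes to the limit because the law of $W$ is fixed.

By (19), replacing $b^n$ by $b^k$ in the drift integral of $X^n$ causes an error of at most $C\|b^n-b^k\|_{0,T}$ in $L^2$. Letting $n\to\infty$ and then $k\to\infty$ shows that $(X,W)$ solves the equation. The argument applies to both (1) and (2).

### Uniqueness and convergence

Let $(X,W)$ be any regular weak solution, and let $b^n\to b$ be any sequence. We show that the finite-dimensional distributions of $X^n$ converge in total variation to those of $X$. This completes (a), and it transfers (b) and (c) to $b$.

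Sample the two-sided Brownian motion from its conditional law given $W$, conditionally independently of $X$. By the definition of a weak solution, its increments after time $t$ are independent of $\mathcal F_t$. Put

$$Y^t=\xi+\theta_{\cdot\wedge t}+R^0,\qquad\pi=\mathcal L(Y^0).$$

We regard (1) as a single equation in $\mathbb R^{Nd}$. Constants may now depend on $N$ and on (3).

*Step 1.* Let $g,v$ be smooth drifts with $[v]\le L$, and let $\Gamma$ be the solution map of $v$. We claim that

$$\int_0^T\big|E\,L^g_t(F\circ\Gamma_t)(Y^t)\big|\,dt\le C\|F\|_\infty[g].\tag{20}$$

Fix $t$, and write $\Psi=L^g_t(F\circ\Gamma_t)$. Let $s$ be the last point of $S\cup\{0\}$ before $t$. Put $\tau_j=2^{-j}T$ and $u_j=(t-\tau_j)\vee s$. Then

$$E\Psi(Y^t)=E\Psi(Y^s)+\sum_{j\ge0}E\big[\Psi(Y^{u_{j+1}})-\Psi(Y^{u_j})\big].$$

Consider a nonzero summand and condition on $\mathcal F_{u_{j+1}}$. The laws of both paths are then $u_{j+1}$-inputs. At the times on which $\Psi$ depends, the paths differ by $\theta_{u_{j+1}}-\theta_{u_j}$ times a step of $\mathcal H$-norm at most $C\tau_j^{-H}$.

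Expand $F\circ\Gamma_t$ by (7), and split the noise as in Lemma 5. We obtain the bound of Lemma 1, with $t_1=t$ and $\tau_1^-=\tau_{j+1}$, multiplied by $C\tau_j^{-H}E|\theta_{u_{j+1}}-\theta_{u_j}|$. By (3), these multipliers have a bounded sum. Summing over $j$ therefore only replaces the first left-gap factor by

$$\Theta(t)=(t-s)^{\alpha H}+\sum_j\tau_j^{\gamma-H-a}\,\varpi((t-\tau_j)_+,t)^{(1-H)/2}.$$

Superadditivity gives $\int_0^T\varpi((t-\tau)_+,t)dt\le\tau\varpi(0,T)$. Since $a<\frac{1-H}2$, the $j$-th term has $L^{1/a}$ norm $O(\tau_j^{\gamma-H})$. So $\Theta\in L^{1/a}$, and (20) follows from the last assertion of Lemma 2, as in Proposition 3.

The same telescoping with $\Psi=G^x_\tau g_t(x,\omega_t)$ gives, for smooth kernels $g$,

$$\big[g(\cdot,\mathcal L(X_\cdot))\big]\le C\|g\|_{0,T}.\tag{21}$$

*Step 2.* For (1), let $v^n$ be the drift on $\mathbb R^{Nd}$ built from $b^n$. For (2), let $v^n=b^n(\cdot,\mathcal L(X_\cdot))$. In both cases $(v^n)$ is Cauchy for $[\,\cdot\,]$, in the second case by (21). By Lemma 8, $\theta^n=\int_0^\cdot v^n_r(X_r)dr$ converges to $\theta$ in $\frac2{1+H}$-variation, as a path in $L^2(\Omega)$.

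Fix $v=v^k$, and let $P_t=\nabla_x(F\circ\Gamma_t)(Y^t+x1_{(t,T]})|_{x=0}$. Between consecutive points of $S$, the quantity $F(\Gamma_tY^t)$ is a random function of $(t,\theta_t)$. It is smooth in $\theta_t$, and it and its derivatives are Lipschitz in $t$, with deterministic bounds. So $P$ also has finite $\frac2{1+H}$-variation in $L^2$ on these intervals.

As $\frac2{1+H}<2$, Taylor's formula and Young integration give, in $L^1$,

$$F(X)-F(\Gamma_0Y^0)=\int_0^TP_t\cdot d(\theta-\theta^k)_t=\lim_{n\to\infty}\int_0^TL^{v^n-v^k}_t(F\circ\Gamma_t)(Y^t)\,dt .$$

By (20),

$$\|\mathcal L(X_S)-\mathcal M(v^k,\pi)\|_{TV}\le C\sup_{n\ge k}[v^n-v^k]\longrightarrow0,\tag{22}$$

uniformly over sets $S$ of a given size. This settles (1).

*Step 3.* For (2), let $\mathcal B^{(n)}$ be the map $\mathcal B$ for the kernel $b^n$. By (22), $\mathcal B^{(n)}(v^k,\pi)\to v^n$ uniformly as $k\to\infty$. Hence (10) gives

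$$[v^n-\mathcal B^{(n)}(v^n,\pi)]\le C\sup_{k\ge n}[v^k-v^n]\longrightarrow0 .$$

The drift $\bar v^n$ of $X^n$ solves $\bar v^n=\mathcal B^{(n)}(\bar v^n,\pi)$ and is bounded by Lemma 6. So (12) gives $[v^n-\bar v^n]\to0$. Together with (10) and (22), this shows that $\mathcal L(X^n_S)\to\mathcal L(X_S)$ in total variation. Theorem A is proved. ∎

## 7. Proof of Theorem B

Let $\mathbf e_1,\mathbf e_2$ be the first two coordinate vectors.

### The case $\alpha<1-\frac1{Hq'}$

Take $X_0=0$ and

$$b^N_t(x,y)=\sqrt N\,\tau^{H-1}1_{[0,\tau]}(t)\sin(\tau^{-H}y_1)\,\mathbf e_2 .$$

Its norm is $O(\sqrt N\tau^{H(1-\alpha)-1/q'})$, which tends to zero for a suitable $\tau=\tau_N$. By symmetry, $\bar X=W$.

By self-similarity and the central limit theorem, the second coordinate of $\tau^{-H}X^1_\tau$ converges in law to a centred Gaussian of variance $1+\operatorname{Var}\int_0^1\sin(W_r\cdot\mathbf e_1)dr>1$. The second coordinate of $\tau^{-H}\bar X_\tau$ is standard Gaussian. This proves the claim.

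### The case $\alpha<\alpha_*:=\frac12-\frac1{2H}$

Let $X_0=U\mathbf e_1$ with $U$ uniform on $[0,2\pi]$, and put $c_*=\int_0^\infty e^{-s^{2H}}ds$. Fix $N$ and a small $\nu\in(0,\alpha_*-\alpha)$. For $\lambda\in\mathbb N$ take

$$b(x,y)=\lambda^{-\alpha_*-\nu}\sin\lambda(x_1-y_1)\,\mathbf e_1+\frac{N-1}{c_*}\,\lambda^{-\alpha_*+\nu}\cos\lambda(x_1-y_1)\,\mathbf e_2 .$$

Then $\|b\|_{\mathcal C^\alpha}\to0$ as $\lambda\to\infty$. The process $\bar X_0+W$ solves (2), because its first coordinate is uniform modulo $2\pi$.

The first coordinates $x=(x^i)_{i\le N}$ of the particles form a closed system. Its kernel is bounded in $\mathcal C^{\alpha_*+\nu}$, uniformly in $\lambda$. We apply our estimates to this system, with regularity $\alpha_*+\nu$ and $q=\infty$.

Write $x^{ij}=x^i-x^j$ and $g(x)=\lambda^{-\alpha_*+\nu}\cos\lambda x^{12}$. The $\mathcal C^{\alpha_*+\nu}$ norm of $g$ is $O(\lambda^{2\nu})$. We claim that

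$$\int_0^1g(x_r)\,dr\longrightarrow-\frac{c_*}{N-1}\quad\text{in }L^1\text{ as }\lambda\to\infty.\tag{23}$$

Cut $[0,1]$ into blocks $[u,u+\delta]$, where $1/\delta=\lceil\lambda^{1/(2H)}\rceil$. By (19) and orthogonality, replacing each block integral by its conditional expectation $E_u$ causes a total error of order

$$\lambda^{2\nu}\delta^{1/2-a}\le\lambda^{2\nu}\delta^{H/2}.$$

Expand $E_ug(x_r)$ in the Duhamel series started at $u$. By Lemmas 1 and 2, the terms with $n\ge2$, summed over all blocks, are of order

$$\lambda^{2\nu}\delta^{2/p-a}\le\lambda^{2\nu}\delta^{(1-H)/2}.$$

Both errors vanish if $\nu$ is small. The term $n=0$ is at most $\lambda^{-\alpha_*+\nu}e^{-c\lambda^2(r-u)^{2H}}$, and it contributes $O(\lambda^{\nu-1/2})$ in total.

Let $\omega$ be the path with drift stopped at $u$. Since $1-2\alpha_*=1/H$, the term $n=1$ equals

$$-\frac{\lambda^{1/H}}{N-1}\int_u^rE_u\Big[\sin\lambda\omega^{12}_r\Big(2\sin\lambda\omega^{12}_s+\sum_{j\ge3}\big(\sin\lambda\omega^{1j}_s-\sin\lambda\omega^{2j}_s\big)\Big)\Big]ds .$$

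Write the products as sums of cosines. Every phase other than $\omega^{12}_r-\omega^{12}_s$ has conditional variance at least $c(r-u)^{2H}$. Those terms contribute $O(\lambda^{-1/H})=o(\delta)$ per block.

The remaining term is $V_{s,r}=E_u\cos\lambda(\omega^{12}_r-\omega^{12}_s)$. It satisfies

$$EV_{s,r}=e^{-\lambda^2(r-s)^{2H}},\qquad V_{s,r}\le e^{-\lambda^2\varsigma^2},$$

where $\varsigma^2$ is the variance of one coordinate of $R^u_r-R^u_s$. The ratio $\varsigma^2/(r-s)^{2H}$ is a function of $(s-u)/(r-s)$. It is bounded below by a positive constant and tends to $1$ at infinity.

Substitute $s=u+\delta y$ and $r=s+\lambda^{-1/H}y'$. Since $\delta\lambda^{1/H}\to\infty$, dominated convergence shows that $\lambda^{1/H}\delta^{-1}\iint_{u<s<r<u+\delta}$ of either exponential tends to $c_*$. Thus the mean of $\lambda^{1/H}\delta^{-1}\iint V_{s,r}$ and a deterministic upper bound for it both tend to $c_*$. It therefore converges to $c_*$ in $L^1$, uniformly over the blocks. This proves (23).

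By exchangeability and (23), the second coordinate of $X^1_1-W^1_1$ tends to $-1$ in $L^1$. Choose $\lambda=\lambda_N$ large enough. Then $\|b^N\|_{\mathcal C^\alpha}\to0$, and the second coordinate of $X^1_1$ converges in law to $\mathcal N(-1,1)$. Under $\bar\mu_1$ it has law $\mathcal N(0,1)$. Testing with $\varphi(x)=\sin x_2$ completes the proof. ∎

## References

1. L. Galeati, K. Lê, A. Mayorcas, *Quantitative propagation of chaos for singular interacting particle systems driven by fractional Brownian motion*, arXiv:2403.05454.
2. E. Hess-Childs, K. Rowan, *Sharp pathwise nonuniqueness for additive SDEs*, arXiv:2604.23883.
3. L. Galeati, M. Gerencsér, *Solution theory of fractional SDEs in complete subcritical regimes*, Forum Math. Sigma 13 (2025).
4. O. Butkovsky, L. Mytnik, *Weak uniqueness for singular stochastic equations*, arXiv:2405.13780.
5. O. Butkovsky, C. Ling, G. Lucertini, *Weak approximation rates for SDEs driven by fractional Brownian motion with bounded drift*, arXiv:2612.16249.
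6. L. Anzeletti, L. Galeati, A. Richard, E. Tanré, *On the density of singular SDEs with fractional noise and applications to McKean–Vlasov equations*, arXiv:2506.11900.
7. D. Lacker, *Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions*, Probab. Math. Phys. 4 (2023).
8. Y. Han, *Entropic propagation of chaos for mean field diffusion with $L^p$ interactions via hierarchy, linear growth and fractional noise*, arXiv:2205.02772.
9. K. Hu, K. Ramanan, W. Salkeld, *A mimicking theorem for processes driven by fractional Brownian motion*, arXiv:2405.08803.
10. P.-E. Jabin, Z. Wang, *Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels*, Invent. Math. 214 (2018).
11. Z. Hao, X. Zhang, X. Zhao, *Quantitative propagation of chaos and fluctuations for kinetic McKean–Vlasov SDEs with singular interaction kernels*, arXiv:2607.13379.
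12. D. Lacker, *Independent projections of diffusions: gradient flows for variational inference and optimal mean field approximations*, arXiv:2309.13332.
13. J.-F. Chassagneux, Ł. Szpruch, A. Tse, *Weak quantitative propagation of chaos via differential calculus on the space of measures*, Ann. Appl. Probab. 32 (2022).
14. A. M. Davie, *Uniqueness of solutions of stochastic differential equations*, Int. Math. Res. Not. (2007).
15. D. Baños, T. Nilssen, F. Proske, *Strong existence and higher order Fréchet differentiability of stochastic flows of fractional Brownian motion driven SDEs with singular drift*, J. Dynam. Differential Equations 32 (2020).
16. G. Glaeser, *Racine carrée d'une fonction différentiable*, Ann. Inst. Fourier 13 (1963).
17. K. Lê, *Stochastic sewing in Banach spaces*, Electron. J. Probab. 28 (2023).
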